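\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\textbf{Asymptotic factorization of critical two--point functions
of odd observables in the lattice $\varphi^4$ model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nearest--neighbor scalar $\varphi^4$ model on $\mathbb Z^d$ is studied at its
critical point, for any $d\ge2$ and any coupling strength. We prove that the
correlation of two odd local polynomials $F$ and $F'$ at separation $x$, divided by
$\langle\varphi_0\varphi_x\rangle$, converges to a product $\cA(F)\cA(F')$. This
establishes and extends the proportionality relation proposed by Kaupu\v zs for odd
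powers of the field. For $d\ge3$ the error is $O(\exp(-\alpha\sqrt{\ln|x|}))$, which
is smaller than every power of $1/\ln|x|$. The results hold for the Ising model too.
The proof is non--perturbative and rests on a successive removal of random--current
clusters.
\end{abstract}

\section{Introduction}

Kaupu\v zs~\cite{K} argued that $\langle\varphi_0^n\varphi_x^m\rangle$ is
asymptotically proportional to $\langle\varphi_0\varphi_x\rangle$ in the critical
$\varphi^4$ model whenever $n$ and $m$ are odd. Outside the Gaussian case, his
non--perturbative argument assumes an asymptotic expansion and a sign property of the
two--point joint probability density. Here we prove the relation for the lattice model
without such assumptions. We also extend it to all odd local polynomials, show that
the amplitude factorizes, and bound the remainder.

The Hamiltonian is
\begin{equation}\label{H}
\frac{\mathcal H}{k_BT}=-\beta\sum_{\langle xy\rangle}\varphi_x\varphi_y
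+\sum_x\left(\varphi_x^2+\lambda(\varphi_x^2-1)^2\right),\qquad\lambda>0,
\end{equation}
with $x\in\mathbb Z^d$ and $\varphi_x\in\mathbb R$. Averages refer to the
infinite--volume limit with free boundary conditions at $\beta=\beta_c$. We write
$|x|$ for the maximum norm, $|x|_1$ for the $\ell^1$ norm, and
$G(x)=\langle\varphi_0\varphi_x\rangle$. An \emph{odd observable} $F$ is a polynomial
in finitely many $\varphi_y$ whose monomials all have odd degree. Its translate by $x$
is $F_x$.

\begin{theorem}
Let $d\ge2$ and $\lambda>0$. There is a linear functional $\cA$ on odd observables,
positive on monomials and with $\cA(\varphi_0)=1$, such that
\begin{equation}\label{main}
\langle F\,F'_x\rangle=\left[\cA(F)\cA(F')+o(1)\right]G(x)
\qquad\mbox{as }|x|\to\infty
\end{equation}
for all odd observables $F,F'$. For $d\ge3$ there is $\alpha=\alpha(d,\lambda)>0$ such
that the term $o(1)$ is
\begin{equation}\label{rate}
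O\left(e^{-\alpha\sqrt{\ln|x|}}\right),
\end{equation}
uniformly in the direction of $x$, with an implied constant depending on $F,F'$. The
same statements hold for the critical nearest--neighbor Ising model.
\end{theorem}

In particular, the amplitudes of~\cite{K} exist and are $C_{nm}=C_nC_m$, where
$C_n=\cA(\varphi_0^n)$. The closest rigorous results known to us are the mixing
theorems for random currents of Aizenman and Duminil-Copin~\cite{ADC}, with an error
$(\ln|x|)^{-1/2}$ for $d\ge4$, and of Panis~\cite{P}, without a rate, for the Ising
model in $d=3$. They are discussed in Sec.~\ref{sec:earlier}.

The idea of the proof is to subtract from the distant observable a linear combination
of fields placed on $K$ intermediate shells. Its correlation with a single field near
the origin is then explicit and exponentially small in $K$. A positivity argument
(Secs.~\ref{sec:removal} and~\ref{sec:cancel}) transfers this cancellation to every odd
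observable near the origin. The shells are chosen in Sec.~\ref{sec:scales}, and the
proof is completed in Sec.~\ref{sec:proof}.

\section{Removal of random--current clusters and correlation functions}
\label{sec:removal}

In this section and the next, we consider a zero--field ferromagnetic Ising model with
pair couplings $J_e$ on a finite set $V$. The spins are $s_i=\kappa\sigma_i$, with
$\sigma_i=\pm1$ and $\kappa>0$. For $D\subset V$, let $\langle\cdot\rangle_D$ be the
model restricted to $D$, with $s_i=0$ for $i\notin D$. Put
\[
G_D(S,R)=\langle SR\rangle_D,\qquad G(S,R)=G_V(S,R).
\]
As an argument of $G_D$, a vertex $v$ stands for $s_v$, and a measure $a$ on $V$ stands
for $\sum_ua(u)s_u$. Let $s_A=\prod_{i\in A}s_i$. We call an observable
\emph{positive} if it is a nonnegative combination of products $s_A$ with $|A|$ odd.
For positive $S,R$, Griffiths' inequalities say that $G_D(S,R)$ is nonnegative and
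increasing in $D$.

We use the random--current representation~\cite{GHS,A}. A current $n$ assigns a
nonnegative integer to each edge and has weight $\prod_eJ_e^{n_e}/n_e!$. Its sources
$\partial n$ are the vertices of odd total current, and its clusters are the
components formed by the edges with $n_e>0$. If $Z_D(T)$ is the total weight of the
currents on $D$ with $\partial n=T$, then $\langle\sigma_T\rangle_D=Z_D(T)/Z_D(\emptyset)$.
Let $\cF_T$ be the event that every cluster contains an even number of vertices of
$T$. Two standard facts are needed.

\emph{Switching lemma.} The weighted sum of a function of $n_1+n_2$ over pairs of
currents with sources $(T_1,T_2)$ equals its weighted sum over pairs with sources
$(T_1\triangle T_2,\emptyset)$ and $n_1+n_2\in\cF_{T_2}$.

\emph{Pairing bound.} The currents with sources $T$ split into classes indexed by the
pairings $\pi$ of $T$. In the class $\pi$ each pair is connected, and the total weight
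is at most $Z_D(\emptyset)\prod_{\{i,j\}\in\pi}\langle\sigma_i\sigma_j\rangle_D$. The
proof is recalled in the Appendix. Summing over $\pi$ gives the Gaussian inequality
\begin{equation}\label{gauss}
\langle s_T\rangle_D\le\sum_\pi\prod_{\{i,j\}\in\pi}G_D(i,j).
\end{equation}

Let $\omega$ be the sum of two independent sourceless currents on $D$, and let
$\cC(u)$ be the vertex set of the cluster of $u$ in $\omega$ (empty if $u\notin D$).
Define the bilinear quantity
\begin{equation}\label{Delta}
\Delta_D(S,R;u)=\kappa^2\left[G_D(S,R)-\E\,G_{D\setminus\cC(u)}(S,R)\right]
-G_D(S,u)G_D(u,R).
\end{equation}

\begin{lemma}
Let $A,B$ be disjoint sets of odd size. If $A=\{u\}$ or $B=\{u\}$, then
$\Delta_D(s_A,s_B;u)=0$. If $u\notin A\cup B$, then
\begin{equation}\label{Dbound}
0\le\Delta_D(s_A,s_B;u)\le\sum_{b\in A\cup B}G(b,u)\sum_\pi\prod_{\{i,j\}\in\pi}G(i,j).
\end{equation}
For $b\in A$, the inner sum is over the pairings of $(A\setminus\{b\})\cup B\cup\{u\}$
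in which some vertex of $A\setminus\{b\}$ is paired outside $A$. For $b\in B$, the
roles of $A$ and $B$ are exchanged. In particular, $\Delta_D=0$ if $|A|=|B|=1$.
\end{lemma}

\begin{proof}
The first claim is immediate from~(\ref{Delta}). For the second we may take $\kappa=1$
and $A\cup B\cup\{u\}\subset D$, since otherwise $\Delta_D=0$. Consider pairs of
currents with sources $(A\cup B,\emptyset)$, and divide all weights by
$Z_D(\emptyset)^2$. Their total weight is $G_D(s_A,s_B)$. Summing over the possible
clusters of $u$ shows that the event that $u$ is not connected to $A\cup B$ has weight
$\E\,G_{D\setminus\cC(u)}(s_A,s_B)$. By switching, $\cF_{B\cup\{u\}}$ has weight
$G_D(s_A,u)G_D(u,s_B)$, and on this event $u$ is connected to $B$. Hence $\Delta_D$ is
the weight of the event that $u$ is connected to some $b\in A\cup B$ while
$\cF_{B\cup\{u\}}$ fails.

Fix $b\in A$ and switch the sources to $(A\setminus\{b\})\cup B\cup\{u\}$ and
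$\{b,u\}$. If the pairing of the first current matched $B\cup\{u\}$ within itself, then
$\cF_{B\cup\{u\}}$ would hold. The pairing bound therefore gives the term $b$
of~(\ref{Dbound}). The case $b\in B$ is symmetric, because $\cF_{A\cup\{u\}}$ and
$\cF_{B\cup\{u\}}$ coincide when the sources are $A\cup B$.
\end{proof}

Let $a_1,\dots,a_K$ be measures on $V$, and set $a_r=a_{\lceil r\rceil}$ for real
$r\in(0,K]$. Independently of $\omega$, mark each vertex $u$ at the times $r$ of a
Poisson process of rate $\kappa^2a_r(u)$. For a finite union of intervals
$I\subset(0,K]$, let $D[I]$ be what is left of $D$ after removing the clusters of all
vertices marked at times in $I$. A single $\omega$ serves for all $I$, so $D[I]$
decreases as $I$ grows.

Given the marks in $I$ and their clusters, the restriction of $\omega$ to $D[I]$ is
again a sum of two independent sourceless currents. Thus, for disjoint $I$ and $I'$
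\emph{in either time order}, $D[I\cup I']$ is obtained by running the construction with
$I'$ afresh in $D[I]$. We call this the Markov property. With $I_r=I\cap(0,r]$, the
set $D[I_r]$ is a finite--state Markov jump process in $r$, and Dynkin's formula
and~(\ref{Delta}) give
\begin{multline}\label{removal}
G_D(S,R)-\E\,G_{D[I]}(S,R)\\
=\E\int_I\sum_ua_r(u)\left\{G_{D[I_r]}(S,u)\,G_{D[I_r]}(u,R)
+\Delta_{D[I_r]}(S,R;u)\right\}dr .
\end{multline}

\section{Cancellation of correlations over many scales}
\label{sec:cancel}

Fix $L\ge1$ and $t=1/(20L)$, and let $K\eps\le t$. Let $V_0,\dots,V_K$ be disjoint
subsets of $V$ with union $U$, and let $a_k$ be supported on $V_k$. Let $P$ be a
positive observable on $V_0$, and $Q,Q'$ positive observables on $V\setminus U$. We
make four assumptions.
\begin{itemize}
\item[(a)] For $v\in V_j$ and $1\le k\le K$,
\[
|G(v,a_k)-t|\le\eps\ \ (j<k),\qquad G(v,a_k)\le Lt\ \ (j=k),\qquad
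G(v,a_k)\le\eps\ \ (j>k).
\]
\item[(b)] $|G(v,Q)-1|\le\eps$ and $|G(v,Q')-1|\le\eps$ for all $v\in U$.
\item[(c)] $\sum_k\sum_ua_k(u)\max_D\Delta_D(S,R;u)\le\eps$ whenever $(S,R)$ is one of
$(P,Q)$, $(P,a_l)$, $(v,Q)$, $(v,Q')$, with $1\le l\le K$ and $v\in U$.
\item[(d)] There is a measure $p$ on $V_0$, of mass $M$, with
$G_D(P,a_k)\le G_D(p,a_k)$ and $G_D(P,Q)\le G_D(p,Q')$ for all $D$ and $k$.
\end{itemize}
Put $\mu_k=(1-t/2)^{K+1-k}$, so that $\frac t2\sum_{l=k}^K\mu_{l+1}=1-\mu_k$.

\begin{proposition}
There is an absolute constant $C_0\ge1$ such that (a)--(d) imply
\begin{equation}\label{prop}
\Big|G(P,Q)-\frac12\sum_{k=1}^K\mu_{k+1}G(P,a_k)\Big|
\le(1+M)\left(4\mu_1+C_0^K\eps\right).
\end{equation}
\end{proposition}

The sum in~(\ref{prop}) does not depend on $Q$. This is what will produce both the
convergence and the factorization.

\begin{proof}
For $1\le k\le K+1$ define
\begin{align*}
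X_k(D,S)&=G_D(S,Q)-\frac12\sum_{l=k}^K\mu_{l+1}G_D(S,a_l),\\
Y_k(D,S)&=\E\Big[G_{D[(k-1,K]]}(S,Q)+\sum_{l=k}^K\mu_{l+1}G_{D[(k-1,l-1]]}(S,a_l)\Big].
\end{align*}
We have to bound $X_1(V,P)$. For positive $S$ we have $Y_k\ge0$, and the Markov
property gives
\begin{equation}\label{Yrec}
Y_k(D,S)=\mu_{k+1}G_D(S,a_k)+\E\,Y_{k+1}(D[(k-1,k]],S).
\end{equation}
We shall show that $Y_k/4\le X_k\le Y_k$ for single spins, up to a small error. Set
\[
e_k=(Y_k/4-X_k)_++(X_k-Y_k)_+,\qquad
\eta_k=\sup_{I\subset(0,k-1]}\ \max_{v\in V_0\cup\dots\cup V_{k-1}}\E\,e_k(V[I],v).
\]
Clearly $\eta_{K+1}=0$.

Fix $k\le K$ and $I\subset(0,k-1]$, and abbreviate
\[
D=V[I],\quad D_r=D[(k-1,r]],\quad a=a_k,\quad\mu=\mu_{k+1},
\]
and $X,Y,e$ for $X_{k+1},Y_{k+1},e_{k+1}$. Let $\E_D$ denote expectation given $D$.
We write $W\lesssim W'$ if $\E(W-W')_+\le C(\eta_{k+1}+K\eps)$ with an absolute
constant $C$. This relation survives summation against nonnegative weights dominated
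by deterministic weights of bounded total mass. Below, these are products of the
weights $a(u)G(v,u)$, whose mass is at most $1$ by~(a). The set $D_r$ has the law of
$V[I\cup(k-1,r]]$, so $\E\,e(D_r,u)\le\eta_{k+1}$ for $u\in V_0\cup\dots\cup V_k$ and
$k-1\le r\le k$.

\medskip\noindent
\emph{Step 1: a spin in $V_k$, before the marks of $V_k$ are used.}
By (a) and (b),
\begin{equation}\label{fresh}
|X_j(V,v)-\mu_j|\le(K+1)\eps\qquad\mbox{for }v\in V_0\cup\dots\cup V_{j-1}.
\end{equation}
Let $u\in V_k$ and $R=Q+\frac12\sum_{l>k}\mu_{l+1}a_l$. Monotonicity in $D$ gives
$|X(D,u)-X(V,u)|\le G(u,R)-G_D(u,R)$. We have $G(w,R)\le3$ for $w\in V_j$, $j<k$. So
by~(\ref{removal}), the mean of the last difference is at most
$3\sum_{j<k}G(u,a_j)+\eps\le4K\eps$. Therefore
\begin{equation}\label{step1}
\E|X(D,u)-\mu|\le6K\eps\qquad(u\in V_k).
\end{equation}

\medskip\noindent
\emph{Step 2: the same spin, while these marks are used.}
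Since $X+e\ge0$, any random $\xi$ with $0\le\xi\le\bar\xi$, where $\bar\xi$ is
determined by $D$, satisfies
\begin{equation}\label{weights}
-\bar\xi\,\E_De(D_r,u)\le\E_D[\xi X(D_r,u)]\le\bar\xi\,\E_D[X(D_r,u)+e(D_r,u)].
\end{equation}
For $u\in V_k$, Eq.~(\ref{removal}) and (c) give
\[
\E_DX(D_r,u)=X(D,u)-\E_D\int_{k-1}^r\sum_wa(w)G_{D_{r'}}(u,w)X(D_{r'},w)\,dr'+O(\eps).
\]
The lower bound in~(\ref{weights}), with~(\ref{step1}), shows that
$\E_DX(D_r,u)\lesssim\mu$. Inserting this into the upper bound in~(\ref{weights}), and
using $G(u,a)\le Lt$, we obtain
\begin{equation}\label{step2}
(1-Lt)\mu\lesssim\E_DX(D_r,u)\lesssim\mu\qquad(u\in V_k).
\end{equation}

\medskip\noindent
\emph{Step 3: the recursion.}
Let $S$ be either $P$ or a vertex $v\in V_0\cup\dots\cup V_{k-1}$. By~(\ref{removal})
and (c),
\begin{gather}
X_k(D,S)=\E_DX(D_k,S)+J(S)-\tfrac12\mu\,G_D(S,a)+O(K\eps),\label{Xrec}\\
J(S)=\int_{k-1}^k\sum_ua(u)\,\E_D\left[G_{D_r}(S,u)X(D_r,u)\right]dr.\nonumber
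\end{gather}
Taking $\bar\xi=G_D(S,u)$ in~(\ref{weights}) and using~(\ref{step2}), we get
\begin{equation}\label{Jup}
0\lesssim J(S)\lesssim\mu\,G_D(S,a).
\end{equation}
For $S=P$ the error here carries an extra factor $M$, because $G(P,a)\le M$ by~(d).

\medskip\noindent
\emph{Step 4: the lower bound on $J(v)$.}
By~(\ref{step2}),
\[
J(v)\gtrsim(1-Lt)\mu\,G_D(v,a)-\int_{k-1}^kT_r\,dr,\qquad
T_r=\sum_ua(u)\,\E_D\left[(G_D-G_{D_r})(v,u)\,X(D_r,u)\right].
\]
The two factors in $T_r$ are correlated. To separate them we expose the \emph{later}
marks first. Let $D'=D[(k,K]]$ and
\[
\zeta(u)=G_{D'}(u,Q)+\sum_{l>k}\mu_{l+1}G_{D[(k,l-1]]}(u,a_l),\qquad u\in V_k.
\]
Then $0\le\zeta(u)\le4$ by (a) and (b). Moreover,
\begin{equation}\label{zeta}
\E_D\zeta(u)=Y(D,u)\le4X(D,u)+4e(D,u)\lesssim4\mu.
\end{equation}
Removing more clusters lowers every term of $\zeta(u)$. By the Markov property,
$Y(D_r,u)$ is thus at most the conditional mean of $\zeta(u)$ given the marks in
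$(k-1,r]$ and their clusters. Since $X\le Y+e$, it follows that
\[
T_r\lesssim\sum_ua(u)\,\E_D\left[(G_D-G_{D_r})(v,u)\,\zeta(u)\right].
\]
Now condition on the marks in $(k,K]$ and their clusters. This determines $\zeta(u)$
and $D'$. We have $D_r\supset D'[(k-1,r]]$, and~(\ref{removal}) applies in $D'$ with
$\Delta=0$. The conditional mean of $G_{D_r}(v,u)$ is therefore at least
\[
G_{D'}(v,u)-\sum_wa(w)G_D(v,w)G(w,u).
\]
Consequently,
\[
T_r\lesssim4\,\E_D(G_D-G_{D'})(v,a)
+\sum_wa(w)G_D(v,w)\sum_ua(u)G(w,u)\,\E_D\zeta(u).
\]
By~(\ref{removal}) and (a), the first term is at most
$4\sum_{l>k}\sum_wa_l(w)G(v,w)G(w,a)\le4K\eps$. By~(\ref{zeta}) and (a), the second is
$\lesssim4Lt\,\mu\,G_D(v,a)$. As $5Lt=1/4$, we conclude that
\begin{equation}\label{Jlow}
J(v)\gtrsim\tfrac34\mu\,G_D(v,a).
\end{equation}

\medskip\noindent
\emph{Step 5: conclusion.}
Insert~(\ref{Jup}) and~(\ref{Jlow}) into~(\ref{Xrec}), and compare with~(\ref{Yrec}).
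This gives $Y_k(D,v)/4\lesssim X_k(D,v)\lesssim Y_k(D,v)$, that is,
$\eta_k\le C(\eta_{k+1}+K\eps)$. Hence all $\eta_k\le C_1^K\eps$, with $C_1$ absolute.

For $S=P$, Eqs.~(\ref{Xrec}) and~(\ref{Jup}) give
$|X_k(D,P)|\lesssim\E_D|X(D_k,P)|+\mu\,G_D(P,a)$, with the error multiplied by $1+M$.
Take $I=(0,k-1]$ and sum the expectations over $k$. The result is
\[
|X_1(V,P)|\le Y_1(V,P)+(1+M)C_2^K\eps .
\]
Let $X_1',Y_1'$ be defined with $Q'$ in place of $Q$. By (d),
$Y_1(V,P)\le\sum_vp(v)Y_1'(V,v)$. The single--spin estimates hold for $Q'$ as well, so
that $Y_1'(V,v)\le4X_1'(V,v)+4C_1^K\eps$ for $v\in V_0$. Together with~(\ref{fresh}),
this proves~(\ref{prop}).
\end{proof}

\section{The critical two--point function at regular scales}
\label{sec:scales}

We return to the model~(\ref{H}). Let $g(m)=G(m\mathbf e_1)$ and
$\chi_m=\sum_{|y|\le m}G(y)$. In this section $c,C>0$ depend only on $d$ and $\lambda$.
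The following known facts also hold for the Ising model.
\begin{itemize}
\item[(i)] The Messager--Miracle-Sol\'e inequalities (\cite{MMS}; \cite[Prop.~5.1]{ADC}):
$g$ is nonincreasing, $g(|y|_1)\le G(y)\le g(|y|)$, and
$G(y+\mathbf e_1)\le G(y+\mathbf e_i)\le G(y)$ if $y_1\ge y_i\ge0$.
\item[(ii)] Simon's bound and the infrared bound (\cite{S,FSS}; see \cite[Sec.~1]{DP}):
$cm^{1-d}\le g(m)\le Cm^{2-d}$ for $m\ge1$.
\item[(iii)] The spectral representation \cite[Prop.~5.3]{ADC}: for each
$y_\perp\in\mathbb Z^{d-1}$, the sequences $g(m)\pm G(m,y_\perp)$, $m\ge0$, are the
moments of positive measures on $[0,1]$.
\item[(iv)] The sliding--scale infrared bound \cite[Thm.~5.6]{ADC}: for $d\ge3$ and
$1\le m\le m'$, $\chi_{m'}/m'^2\le C\chi_m/m^2$.
\end{itemize}
In the Appendix we deduce from (i)--(iii) that, for neighbors $y,y'$ with $|y|$ large,
\begin{equation}\label{grad}
|G(y')-G(y)|\le C\min\left\{|y|^{-1}g(\lfloor|y|/4\rfloor),\ |y|^{-1/2}G(y)\right\}.
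\end{equation}

Put $\Phi(m)=m^{d-1/2}g(m)$, and call a radius $\rho$ \emph{regular} if
$\Phi(m)\le\Phi(\rho)$ for $1\le m\le\rho$. By (ii), $\Phi(m)\ge c\sqrt m$, so there
are arbitrarily large regular radii. For such a radius
$g(m)\le(\rho/m)^{d-1/2}g(\rho)$ when $m\le\rho$, and (i) gives
\begin{equation}\label{chi}
c\rho^dg(\rho)\le\chi_\rho\le\chi_{2\rho}\le C\rho^dg(\rho).
\end{equation}
If $\rho$ is also large, $\rho/2\le|u|_1\le\rho$ and $|v|_1\le\rho/(4d)$, then (i)
and~(\ref{grad}) give
\begin{equation}\label{shell}
g(\rho)\le G(u)\le Cg(\rho),\qquad|G(u-v)-G(u)|\le C\frac{|v|_1}{\rho}\,g(\rho).
\end{equation}

For small $\delta>0$ we need regular radii $\rho_1<\dots<\rho_K$, with
$g_k=g(\rho_k)$, such that
\begin{equation}\label{radii}
\rho_{k-1}\le\delta\rho_k,\qquad g_k\le\delta g_{k-1}\quad(1\le k\le K),
\qquad\rho_K\le\delta\sqrt n .
\end{equation}
Here $\rho_0=g_0=1$, and $n$ will be a lower bound on $|x|$. If $g(m)\to0$, such radii
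exist for any $K$ and $\delta$ once $n$ is large.

For $d\ge3$ this can be made quantitative. Let $\rho_k$ be the least $m$ with
$\Phi(m)\ge\delta^{-2dk}$. This radius is regular, and $\rho_k\le C\delta^{-4dk}$. As
$g$ is nonincreasing, $\Phi(\rho_k)<2^d\delta^{-2dk}$, and therefore
$\rho_k/\rho_{k-1}\ge c\delta^{-2}$. By (iv) and~(\ref{chi}), or by (ii) when $k=1$,
\[
g_k\le C(\rho_{k-1}/\rho_k)^{d-2}g_{k-1}\le C\delta^2g_{k-1}.
\]
Thus, for $d\ge3$ and small $\delta$,
\begin{equation}\label{room}
\mbox{(\ref{radii}) can be satisfied whenever }\ C\delta^{-4dK-1}\le\sqrt n .
\end{equation}

\section{The asymptotic proportionality relation}
\label{sec:proof}

We now prove the Theorem, first assuming $g(m)\to0$. By linearity, $F$ and $F'$ may be
taken to be monomials, with supports $\Gamma$ and $\Gamma'$. Constants may now depend
on $F,F'$, except for $L$, $t$, $C_0$ and the exponents of the decay rates. Let $K$ be
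large and $\delta=(2C_0)^{-K}$. Choose radii satisfying~(\ref{radii}), and let
$|x|\ge n$. Define
\[
\Sigma_k=\{u:\rho_k/2\le|u|_1\le\rho_k\},\qquad
a_k(u)=\frac{t\,\mathbf 1(u\in\Sigma_k)}{\sum_{w\in\Sigma_k}G(w)} .
\]
The mass of $a_k$ is at most $t/g_k$. By~(\ref{chi}) and~(\ref{shell}), there is
$L=L(d,\lambda)\ge1$ such that $\sum_ua_k(u)G(u-v)\le Lt/2$ for $v\in\Sigma_k$. This
fixes $L$ and $t=1/(20L)$.

By the second bound in~(\ref{grad}) and by $\rho_K\le\delta\sqrt n$,
\begin{equation}\label{far}
G(z-v)=(1+O(\delta))\,G(x)\qquad
\mbox{for }z\in x+(\Gamma'\cup\{0\}),\ \ v\in\Gamma\cup\Sigma_1\cup\dots\cup\Sigma_K .
\end{equation}
Suppose that for some constant $\nu>0$ and the same points $v$,
\begin{equation}\label{hyp}
\langle\varphi_vF'_x\rangle=(1+O(\delta))\,\nu\,G(x).
\end{equation}
We claim that then
\begin{equation}\label{key}
\frac{\langle FF'_x\rangle}{\nu\,G(x)}=\gamma+O\left((1-t/2)^K\right),\qquad
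\gamma=\frac12\sum_{k=1}^K\mu_{k+1}\sum_ua_k(u)\langle F\varphi_u\rangle .
\end{equation}

To prove~(\ref{key}) we use the Griffiths--Simon approximation~\cite{SG}. In a finite
box $\Lambda$, the model~(\ref{H}) is the limit $N\to\infty$, with convergence of all
moments, of Ising ferromagnets on $V=\Lambda\times\{1,\dots,N\}$. These are symmetric
under permutations within each block $\{y\}\times\{1,\dots,N\}$, the field is
$\varphi_y=N^{-1}\sum_js_{(y,j)}$, and $\kappa\propto N^{1/4}$. Since $\kappa^2/N\to0$,
induction on the degree shows that correlations of spins at \emph{distinct} vertices
converge to the corresponding $\varphi^4$ correlations. For the Ising model simply take
$N=\kappa=1$.

Represent a monomial $\varphi_{y_1}\cdots\varphi_{y_m}$ by the average of
$s_{(y_1,j_1)}\cdots s_{(y_m,j_m)}$ over the choices of distinct vertices. Let $P$, $Q$
and $Q'$ represent
\[
F,\qquad\frac{F'_x}{\nu\,G(x)}\qquad\mbox{and}\qquad
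\frac{1}{|\Gamma'|\,G(x)}\sum_{z\in x+\Gamma'}\varphi_z .
\]
Let $V_0$ and $V_k$ consist of the blocks over $\Gamma$ and $\Sigma_k$, and spread
$a_k(u)$ evenly over the block of $u$. We check (a)--(d) with $\eps=C\delta$, for large
$\Lambda$ and then large $N$. Only finitely many correlations are involved, up to block
symmetry, so it is enough to use their limiting values.

(a) The case $j<k$ follows from~(\ref{shell}) and $\rho_{k-1}\le\delta\rho_k$. The case
$j=k$ follows from the choice of $L$; the diagonal term $\kappa^2a_k(u)/N$ tends to
zero, or is already included if $N=1$. For $j>k$, regularity gives $G(u-v)\le Cg_j$,
and the sum is at most $Cg_j/g_k\le C\delta$.

(b) This is~(\ref{hyp}) for $Q$ and~(\ref{far}) for $Q'$.

(c) Take $u\in V_k$ and a term of~(\ref{Dbound}), say with $b\in A$. The set
$A\setminus\{b\}$ has even size, so at least two pairs leave it. At least one of them
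joins $A$ to $B$, and if $|B|=1$ the other contains $u$. The same holds with $A$ and
$B$ exchanged. In all the cases listed in (c), the vertex $u$ therefore occurs in two
factors which link it to the support of $P$ or of $Q$. Each is at most $Cg_k$, because
$G(x)\le g_K$. A further factor links $A$ to $B$. It is at most $CG(x)$ if the second
observable is $Q$, and at most $Cg_l$ if it is $a_l$. It is compensated by the
normalization of $Q$ or by the mass of $a_l$. The remaining factors are bounded. Hence
$\Delta_D\le Cg_k^2$, and the sum in (c) is at most $C\sum_kg_k\le C\delta$. For
$(v,Q')$ we have $\Delta_D=0$.

(d) In~(\ref{gauss}), every pairing of the union of two odd sets contains a pair which
joins them. Keep that pair, bound the others by constants, and average over the
blocks. This gives (d), with $p$ a constant multiple of $\sum_{y\in\Gamma}\varphi_y$.

Now apply the Proposition, and let $N\to\infty$ and $\Lambda\uparrow\mathbb Z^d$. Since
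$C_0^K\delta=2^{-K}\le(1-t/2)^K$, we obtain~(\ref{key}).

We use~(\ref{key}) twice. First take $F'=\varphi_0$ and $\nu=1$, for which~(\ref{hyp})
is~(\ref{far}). The number $\gamma$ is the same for all $|x|\ge n$. Hence
$\langle F\varphi_x\rangle/G(x)$ satisfies Cauchy's criterion. Its limit $\cA(F)$ obeys
\begin{equation}\label{gam}
\gamma=\cA(F)+O\left((1-t/2)^K\right).
\end{equation}
If $F=\varphi_yF^{\circ}$, Griffiths' inequality gives
$\langle F\varphi_x\rangle\ge\langle F^{\circ}\rangle G(x-y)$, so that
$\cA(F)\ge\langle F^{\circ}\rangle>0$. For $d\ge3$, condition~(\ref{room}) allows
$n=|x|$ and $K=\lfloor c_1\sqrt{\ln n}\rfloor$, with $c_1=c_1(d,\lambda)>0$. Thus
\begin{equation}\label{one}
\langle F\varphi_x\rangle=\left[\cA(F)+O\left(e^{-\alpha_1\sqrt{\ln|x|}}\right)\right]G(x),
\qquad\alpha_1=\alpha_1(d,\lambda)>0 .
\end{equation}

Next let $F'$ be any monomial and $\nu=\cA(F')$. For fixed $K$ and fixed radii, the
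limit just proved, applied to $F'$, gives~(\ref{hyp}) for all large $|x|$.
Eqs.~(\ref{key}) and~(\ref{gam}) then give~(\ref{main}), since $K$ is arbitrary. For
$d\ge3$ take $n=|x|$ and $K=\lfloor c_2\sqrt{\ln n}\rfloor$, with $c_2\le c_1$ so small
that $\delta\ge e^{-\alpha_1\sqrt{\ln(n/2)}}$. Then~(\ref{hyp}) follows
from~(\ref{one}) and~(\ref{far}), and we obtain~(\ref{rate}).

It remains to treat the possibility that $g(m)\not\to0$. By (ii) this could happen only
for $d=2$, and it does not happen for the Ising model. It is not expected for the
model~(\ref{H}) either, but we need not exclude it. By \cite[Thm.~1.1]{GPPS}, every
translation--invariant Gibbs state is a convex combination of the plus and minus
states. These states are mixing and have finite moments of all orders
\cite[Sec.~2]{GPPS}. By symmetry, the free state is their average. Thus
$\langle FF'_x\rangle\to\langle F\rangle^+\langle F'\rangle^+$ and
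$G(x)\to(\langle\varphi_0\rangle^+)^2>0$. So~(\ref{main}) holds with
$\cA(F)=\langle F\rangle^+/\langle\varphi_0\rangle^+$, which is positive on monomials
by Griffiths' inequality. The Theorem is proved.

\section{The amplitude $C_3$ and the equation of motion}

The lowest nontrivial amplitude can be found exactly. Integration by parts in
$\varphi_0$ gives the classical Schwinger--Dyson identity
\begin{equation}\label{SD}
\Big\langle\Big[4\lambda\varphi_0^3+(2-4\lambda)\varphi_0
-\beta_c\sum_{|y|_1=1}\varphi_y\Big]\mathcal O\Big\rangle
=\Big\langle\frac{\partial\mathcal O}{\partial\varphi_0}\Big\rangle
\end{equation}
for every polynomial $\mathcal O$. Take $\mathcal O=\varphi_x$, divide by $G(x)$ and
use~(\ref{grad}). This yields
\begin{equation}\label{C3}
C_3=1+\frac{d\beta_c-1}{2\lambda}.
\end{equation}
For the parameters $d=2$, $\lambda=1$, $\beta_c\approx0.680605$ used in~\cite{K}, it
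gives $C_3\approx1.1806$ and $C_{33}\approx1.394$.

Let $W_3=\varphi^3-C_3\varphi$, and let $\nabla^2$ be the lattice Laplacian.
Then~(\ref{SD}) says that
\[
\beta_c\langle(\nabla^2\varphi)_0\,\mathcal O\rangle
=4\lambda\langle W_3(0)\,\mathcal O\rangle
\]
whenever $\mathcal O$ does not involve $\varphi_0$. This has the form of the equation
of motion of Rychkov and Tan~\cite{RT}, which was questioned in~\cite{K}. It is an
identity between correlations at separated points. It places no constraint on
individual configurations, so the objection in~\cite{K} does not apply to it.

The Theorem gives a related statement for every odd observable. The single subtraction
$F\mapsto F-\cA(F)\varphi_0$ removes the term of order $G(x)$ from the correlations of
$F$ with all odd observables at once.

\section{Relation to earlier rigorous results}
\label{sec:earlier}

Aizenman and Duminil-Copin~\cite{ADC} proved that, for $d\ge4$, a critical random
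current near one of its sources forgets the position of the other. Their method also
covers the Griffiths--Simon class. It moves the source to an intermediate point by
switching, and controls the resulting weight by a variance estimate over $K$ scales.
The error is $K^{-1/2}$, that is, $(\ln|x|)^{-1/2}$. Panis~\cite{P} extended the mixing
property to the Ising model in $d=3$, without a rate, and constructed the incipient
infinite cluster of the FK--Ising model. Such theorems lead to ratio limits of the
type~(\ref{main}), so we claim no novelty for the bare Ising limit.

We take from~\cite{ADC} the idea of intermediate sources on regular scales.
Conditioning on a current cluster goes back to Aizenman~\cite{A}, and the first bound
in~(\ref{grad}) is a version of \cite[Prop.~5.9]{ADC}. The new ingredient is the
Proposition. It replaces the variance estimate by a cancellation exponential in $K$,
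in the spirit of Doeblin's argument for Markov chains.

Successive removal of FK clusters, and marked random currents, are used for other
purposes by Li, Mei and Xia~\cite{LMX}. They also describe recent work of Huang on the
Ising model in $d=3$, which includes a factorization estimate for a close pair of
points. We know that work only through~\cite{LMX}, and do not use it or compare rates
with it.

Finer asymptotics are available in special regimes. These include the planar Ising
model~\cite{CHI}, and weak coupling in $d=4$~\cite{ST} and $d>4$~\cite{Sakai}. Our
argument needs no small coupling, no exact solution, and no assumption that the
exponent $\eta$ exists.

\section{Summary and conclusions}

The proportionality relation of~\cite{K} holds in the critical lattice $\varphi^4$
model for every $d\ge2$ and every $\lambda>0$. It holds for all odd local polynomials,
and the matrix of amplitudes has rank one. For $d\ge3$ the relative error is
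$O(e^{-\alpha\sqrt{\ln|x|}})$.

Some questions are left open. The true error is expected to be a power of $|x|$. Our
bound is weaker because neighboring shells must be separated by a factor $e^{cK}$,
which leaves room for only about $\sqrt{\ln|x|}$ of them. For $d=2$ we prove
convergence without a rate. The continuum model with a sharp momentum cut--off, also
considered in~\cite{K}, is not ferromagnetic in the sense used here and is not covered.

\section*{Appendix}

\emph{The pairing bound}~\cite{A}. We use induction on $|T|$, simultaneously for all
graphs. Order the vertices and edges, and start a walk at the first source $i$. At each
step, inspect the uninspected edges at the current vertex in order, and cross the first
one with odd current. By parity, the walk $\gamma$ can be continued until it first
reaches another source $j$. Pair $i$ with $j$.

The walk determines the inspected edges and their parities. Summing over the currents
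on these edges gives a factor $w(\gamma)$. The remaining current has sources
$T\setminus\{i,j\}$ and lives on the graph $D_\gamma$ of uninspected edges. By
induction and Griffiths' inequality, its class $\pi'$ has weight at most
$Z_{D_\gamma}(\emptyset)\prod_{\{k,l\}\in\pi'}\langle\sigma_k\sigma_l\rangle_D$.
Finally, $w(\gamma)Z_{D_\gamma}(\emptyset)$ is the weight of the currents with sources
$\{i,j\}$ whose walk is $\gamma$. Its sum over $\gamma$ is therefore at most
$Z_D(\{i,j\})=Z_D(\emptyset)\langle\sigma_i\sigma_j\rangle_D$.

\medskip
\emph{The estimate}~(\ref{grad}). By lattice symmetry, we may take the edge to be
$\{y,y+\mathbf e_i\}$, where all coordinates of $y$ are nonnegative and $y_1=|y|=n$.
Put $f(m)=G(m,y_\perp)$ and $b=f(n)-f(n+1)$. By (i),
$0\le G(y)-G(y+\mathbf e_i)\le b$.

Let $\partial$ be the forward difference in $m$. By (iii), $g(m)=\int z^m\,d\nu(z)$ for
a positive measure $\nu$ on $[0,1]$, and for $j=1,2$,
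\[
|\partial^jf(m)|\le\int z^m(1-z)^j\,d\nu(z)\le Cm^{-j}g(\lfloor m/2\rfloor).
\]
The case $j=1$ gives the first bound. The case $j=2$ and (ii) give
$|\partial^2f(m)|\le Cn^{-d}$ for $m\ge n$. As in Landau's inequality, we then have,
for every integer $h\ge1$,
\[
0\le f(n+h)\le f(n)-hb+Ch^2n^{-d}.
\]
By (i) and (ii), $n^{-d}\le Cf(n)/n$. Choosing $h=\lceil\sqrt n\,\rceil$ gives
$b\le Cn^{-1/2}G(y)$. For large $n$ the values of $G$ at the two ends of the edge are
thus comparable, and~(\ref{grad}) holds for either end.

\begin{thebibliography}{99}
\bibitem{K} J.~Kaupu\v zs, Critical two--point correlation functions and ``equation of
motion'' in the $\varphi^4$ model, arXiv:1511.05764.
\bibitem{ADC} M.~Aizenman, H.~Duminil-Copin, Marginal triviality of the scaling limits
of critical 4D Ising and $\phi^4_4$ models, Ann. Math. {\bf 194} (2021) 163.
\bibitem{P} R.~Panis, The incipient infinite cluster of the FK-Ising model in dimensions
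$d\ge3$ and the susceptibility of the high-dimensional Ising model, arXiv:2406.15243.
\bibitem{GHS} R.~B.~Griffiths, C.~A.~Hurst, S.~Sherman, J. Math. Phys. {\bf 11} (1970) 790.
\bibitem{A} M.~Aizenman, Commun. Math. Phys. {\bf 86} (1982) 1.
\bibitem{MMS} A.~Messager, S.~Miracle-Sol\'e, J. Stat. Phys. {\bf 17} (1977) 245.
\bibitem{S} B.~Simon, Commun. Math. Phys. {\bf 77} (1980) 111.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, T.~Spencer, Commun. Math. Phys. {\bf 50} (1976) 79.
\bibitem{DP} H.~Duminil-Copin, R.~Panis, New lower bounds for the (near) critical Ising
and $\varphi^4$ models' two-point functions, arXiv:2404.05700.
\bibitem{SG} B.~Simon, R.~B.~Griffiths, Commun. Math. Phys. {\bf 33} (1973) 145.
\bibitem{GPPS} T.~S.~Gunaratnam, C.~Panagiotis, R.~Panis, F.~Severo, Random tangled
currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the
phase transition, arXiv:2211.00319.
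\bibitem{RT} S.~Rychkov, Z.~M.~Tan, J. Phys. A {\bf 48} (2015) 29FT01.
\bibitem{LMX} X.~Li, W.~Mei, A.~Xia, Scaling relations for the three-dimensional Ising
model, arXiv:2612.27027.
\bibitem{CHI} D.~Chelkak, C.~Hongler, K.~Izyurov, Ann. Math. {\bf 181} (2015) 1087.
\bibitem{ST} G.~Slade, A.~Tomberg, Commun. Math. Phys. {\bf 342} (2016) 675.
\bibitem{Sakai} A.~Sakai, Application of the lace expansion to the $\varphi^4$ model,
arXiv:1403.5714.
\end{thebibliography}
\end{document}
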